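\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand\E{\mathbb E}
\renewcommand\Pr{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\ba{\overline{\alpha}}
\newcommand\cT{\mathcal T}

\begin{document}
\title{Independent sets in sparse graphs with clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alon, Krivelevich and Sudakov conjectured that graphs of maximum degree $d$
with no copy of a fixed graph $F$ have chromatic number at most
$(c(F)+o(1))d/\log d$, and Anderson, Bernshteyn and Dhawan conjectured that
$c(F)$ may be taken independent of $F$. We disprove the latter conjecture.
For fixed $r$ and all large $d$ we construct $K_r$-free graphs of maximum
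degree at most $d$ and independence ratio at most
$(2+\eps_r)\log d/(d\log r)$, where $\eps_r\to0$ as $r\to\infty$.
The construction adapts the random graphs with clustering of Bollob\'as,
Janson and Riordan: every edge of a sparse random hypergraph is replaced by
a blow-up of a fixed graph. It has smaller independence ratio than a random
regular graph for every $F$ that is not $3$-colourable. It also shows that
Alon's bound for graphs with $t$-colourable neighbourhoods is of the right
order for all $t\le d$, and it refutes a conjecture of Davies, Jenssen,
Perkins and Roberts on the average size of an independent set. Finally, we
prove that graphs of this type asymptotically minimize the logarithm of the
number of independent sets among all $K_r$-free graphs.
\end{abstract}

\section{Introduction and results}\label{sec_ir}

A graph with $n$ vertices and maximum degree $d$ has an independent set of
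size at least $n/(d+1)$. Ajtai, Koml\'os and Szemer\'edi~\cite{AKSz} gained
a factor of order $\log d$ for triangle-free graphs, and
Shearer~\cite{Sh83} sharpened their bound to $(1-o(1))n\log d/d$. Ajtai,
Erd\H os, Koml\'os and Szemer\'edi~\cite{AEKS} conjectured that the same
order of magnitude holds when any fixed graph $F$ is forbidden, and Alon,
Krivelevich and Sudakov~\cite{AKSu} made the corresponding conjecture for
the chromatic number. Shearer~\cite{Sh95} and Johansson~\cite{Joh} came
within a factor $\log\log d$ of these two statements. Our subject is how
the constants in them must depend on $F$; we neither prove nor use the
statements themselves.

Let $a_F(d)$ be the infimum of the independence ratio $\alpha(G)/|G|$ over
all $F$-free graphs $G$ of maximum degree at most $d$, and set
\[
 \gamma(F)=\limsup_{d\to\infty}\frac{d}{\log d}\,a_F(d).
\]
Let $c(F)\le\infty$ be the least constant such that all these graphs have
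chromatic number at most $(c(F)+o(1))d/\log d$. Since
$\chi(G)\ge|G|/\alpha(G)$, we have $c(F)\ge1/\gamma(F)$. Using random regular
graphs, Bollob\'as~\cite{Bol} showed that
\begin{equation}\label{old}
 \gamma(F)\le2\qquad\text{and hence}\qquad c(F)\ge1/2
\end{equation}
whenever $F$ contains a cycle. As far as we know, \eqref{old} has not been
improved for any $F$.

Results in the other direction have suggested that the constants do not
really depend on $F$. Molloy~\cite{Mol} proved that $c(K_3)\le1$. Anderson,
Bernshteyn and Dhawan proved that $c(F)\le1$ for all bipartite
$F$~\cite{ABD1}, and that $c(K_{1,t,t})\le4$ for all $t$~\cite{ABD2}.
Dhawan, Janzer and Methuku~\cite{DJM} extended Shearer's bound
$a_F(d)\ge(1-o(1))\log d/d$ to every $3$-colourable $F$. Anderson,
Bernshteyn and Dhawan conjectured (see~\cite{ABD1,ABD2}) that a single
absolute constant bounds $c(F)$ for all $F$. We shall show that this is
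false.

Our examples come from an idea of Bollob\'as, Janson and
Riordan~\cite{BJR}, who modelled networks with clustering by taking a sparse
random hypergraph and replacing each hyperedge by a small graph, called an
\emph{atom}. The resulting graph looks locally like a tree of atoms, so its
small $2$-connected subgraphs are decided by the atoms alone, while
globally it is random enough to be analysed. They used this to study the
giant component. We use the first property to exclude $F$, and the second to
exclude large independent sets.

All logarithms are natural. We write $|G|$ for the number of vertices of $G$
and $\Delta(G)$ for its maximum degree. The independence polynomial is
$Z_G(\la)=\sum_I\la^{|I|}$, summed over all independent sets including the
empty one. Thus $i(G)=Z_G(1)$ is the number of independent sets; their
average size is denoted by $\ba(G)$. An event holds \emph{whp} if its
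probability tends to $1$ as $n\to\infty$ with all other parameters fixed.

\subsection{The model}

Let $A$ be a graph with $s\ge2$ vertices, and let $n$ be a multiple of $s$.
A \emph{layer} is a graph on $[n]$ obtained by taking $n/s$ disjoint copies
of $A$, the atoms, and mapping their vertices to $[n]$ by a uniformly random
bijection. We write $G(n,A,D)$ for the union of $D$ independent layers.
Every vertex lies in exactly $D$ atoms, so the maximum degree is at most
$D\Delta(A)$.

Our atoms will be blow-ups. Given a graph $H$, let $H(b)$ be obtained by
replacing each vertex by an independent set of size $b$ and each edge by a
complete bipartite graph. We keep $H$ fixed, and take $D$ of order $\log d$
and $b$ of order $d/\log d$.

\begin{remark}
In~\cite{BJR} the atoms are placed independently, so in the homogeneous case
the number containing a given vertex is asymptotically Poisson. That version
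is of no use here. If the mean is $D$, then a proportion $e^{-D}$ of the
vertices are isolated, and since $D$ will be a small multiple of $\log d$,
these alone form far too large an independent set. This is why we use
layers.
\end{remark}

The quality of the construction is measured by one parameter. If $H$ has at
least one edge, and $m(H)$ is its number of maximal independent sets, put
\begin{equation}\label{sigma}
 \sigma(H)=\frac{\Delta(H)}{|H|}\cdot
 \frac{\log m(H)}{\log^2\bigl(|H|/\alpha(H)\bigr)}.
\end{equation}
For example, $\sigma(K_t)=(t-1)/(t\log t)$. We shall see that blow-ups of $H$
give graphs with independence ratio at most $(4\sigma(H)+o(1))\log d/d$.

\subsection{Main results}

Our main result disproves the conjecture of Anderson, Bernshteyn and Dhawan,
and also its weaker form for independent sets.

\begin{theorem}\label{th1}
As $r\to\infty$ we have
\[
 \gamma(K_r)\le\frac{2+o(1)}{\log r}
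 \qquad\text{and hence}\qquad
 c(K_r)\ge\Bigl(\frac12-o(1)\Bigr)\log r.
\]
\end{theorem}

The phenomenon is not confined to large cliques. It starts at $K_4$, and
needs only that $F$ has large chromatic number.

\begin{theorem}\label{th2}
If $\chi(F)=t+1\ge4$, then
\[
 \gamma(F)\le\min\Bigl\{1.91,\ \frac{4(t-1)}{t\log t}\Bigr\}.
\]
\end{theorem}

So random regular graphs can be asymptotically extremal only if $F$ is
$3$-colourable. Also, $\gamma(F)<1$ whenever $\chi(F)\ge52$, so the bound
of~\cite{DJM} fails for every such $F$.

For graphs with bounded local chromatic number there are matching lower
bounds. Alon~\cite{Alon} proved that if $G$ has average degree $d\ge1$ and
every neighbourhood in $G$ is $t$-colourable, then
$\alpha(G)\ge c|G|\log d/(d\log(t+1))$, where $c>0$ is absolute.
Johansson~\cite{Joh} proved the corresponding bound
$O(d\log(t+1)/\log d)$ on the chromatic number in terms of the maximum
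degree; see also~\cite{BGG,BKNP}. The next result shows that the dependence
on $t$ is correct in both, even if balls of any fixed radius are required to
be $t$-colourable.

\begin{theorem}\label{th3}
There is an absolute constant $C$ such that for all integers $d\ge t\ge2$
and $g\ge1$ there is a graph $G$ with $\Delta(G)\le d$, in which every ball
of radius $g$ is $t$-colourable, and
\[
 \frac{\alpha(G)}{|G|}\le C\,\frac{\log d}{d\log t}.
\]
\end{theorem}

For the average size of an independent set we can identify the leading
constant as well. The same calculation concerns a conjecture of Davies,
Jenssen, Perkins and Roberts~\cite{DJPR}, that for each fixed $r$ every
$K_r$-free graph of minimum degree $d$ has $\alpha(G)/\ba(G)\ge2-o(1)$ as
$d\to\infty$. For large $r$ this fails even for regular graphs.

\begin{theorem}\label{th4}
For every $\delta>0$ the following statements hold for all sufficiently
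large $t$.
\begin{enumerate}
\item[\textup{(i)}] For all $d\ge d_0(t,\delta)$, the infimum of $\ba(G)/|G|$
over graphs with maximum degree at most $d$ and $t$-colourable
neighbourhoods lies between $(1-\delta)\log d/(d\log t)$ and
$(1+\delta)\log d/(d\log t)$.
\item[\textup{(ii)}] There are $K_{t+1}$-free regular graphs $G$ of
arbitrarily large degree with $\alpha(G)\le(1+\delta)\ba(G)$.
\end{enumerate}
\end{theorem}

We do not prove a lower bound matching Theorem~\ref{th1} for all $K_r$-free
graphs. What we can show is that no other construction does much better than
ours with the best choice of $H$. Let $\iota_r(d)$ be the infimum of
$\log i(G)/|G|$ over $K_r$-free graphs of maximum degree at most $d$, and
let $\sigma_r$ be the infimum of $\sigma(H)$ over $K_r$-free graphs $H$ with
at least one edge.

\begin{theorem}\label{th5}
For every $r\ge3$ we have
\[
 \lim_{d\to\infty}\frac{d}{\log^2d}\,\iota_r(d)=\sigma_r
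\]
and
\[
 \sigma_r\le\liminf_{d\to\infty}\frac{d}{\log d}\,a_{K_r}(d)
 \le\gamma(K_r)\le4\sigma_r.
\]
\end{theorem}

For $r=3$ the first limit was shown in~\cite{DJPR} to equal $1/2$.

\subsection{Relationship to earlier constructions}

Besides~\cite{BJR}, our construction has two sources in Ramsey theory.
Placing small graphs on the edges of a hypergraph of large girth goes back
at least to Ne\v set\v ril and R\"odl~\cite{NR}. Alon and R\"odl~\cite{AR}
showed that a union of random copies of a graph with few independent sets
has small independence number, and our first moment calculation is of their
type. Random blow-ups were used in this way by Wigderson~\cite{Wig} and by
Sawin~\cite{Saw}, who took the base graph to be random, as we shall for
Theorem~\ref{th1}. Hefty, Horn, King and Pfender~\cite{HHKP} overlaid two
random blow-ups to bound $R(3,k)$. In~\cite{AR,Saw,Wig} the copies receive
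different colours, so cliques in their union do no harm. Here the union
itself must be $K_r$-free, and breaking each layer into small atoms achieves
this.

When $r$ grows with $d$, say $r\ge\log^2d$, dense random graphs already have
independence ratio $O(\log d/(d\log r))$; see~\cite{BGG,BKNP} for this
range. Such graphs contain cliques of order at least $\log d$, and so by
themselves say nothing about fixed $r$. The point of the model is that it
turns one such finite example into examples of every large degree, with the
same clique number.

In Section~\ref{sec_loc} we describe the local structure of $G(n,A,D)$, and
in Section~\ref{sec_ind} we bound its independence polynomial.
Theorems~\ref{th1}--\ref{th3} are proved in Section~\ref{sec_atoms} by
choosing suitable atoms. Theorem~\ref{th4} is proved in
Section~\ref{sec_av}, using a recursion on the tree of atoms. In
Section~\ref{sec_lim} we prove Theorem~\ref{th5} and pose two questions.

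\section{Local structure}\label{sec_loc}

The \emph{ball} of radius $g$ about a vertex is the subgraph induced by the
vertices within distance $g$ of it. A \emph{block} is a maximal
$2$-connected subgraph or a bridge.

\begin{definition}
A graph $G$ is \emph{$(H,g)$-clustered} if every block of every ball of
radius $g$ in $G$ is isomorphic to a subgraph of a blow-up of $H$.
\end{definition}

\begin{lemma}\label{l_free}
Let $G$ be $(H,g)$-clustered, where $g\ge1$. If $r\ge3$ and $H$ is
$K_r$-free, then so is $G$. If $H$ is $t$-colourable, then so is every ball
of radius $g$ in $G$, and $G$ is $F$-free whenever $\chi(F)>t$ and
$|F|\le g$.
\end{lemma}
\begin{proof}
Blowing up changes neither the clique number nor the chromatic number. A
copy of $K_r$ lies in a ball of radius $1$ and is $2$-connected, so it lies
in a block of a ball of radius $g$. A graph is $t$-colourable if all its
blocks are. Finally, if $\chi(F)>t$ then some component of $F$ is not
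$t$-colourable, and any copy of this component lies in a ball of radius
$|F|$.
\end{proof}

Let $G^+\supseteq G(n,A,D)$ be the graph obtained by replacing every atom by
a complete graph. Call a vertex $v$ \emph{$g$-good} if the atoms meeting the
ball of radius $g$ about $v$ in $G^+$ can be listed so that each one after
the first shares exactly one vertex with the union of its predecessors.
Otherwise $v$ is \emph{$g$-bad}. Let $G_g(n,A,D)$ be obtained from
$G(n,A,D)$ by deleting all $g$-bad vertices.

\begin{lemma}\label{l_loc}
For fixed $A$, $D$ and $g$, whp at most $\sqrt n$ vertices are $g$-bad. If
$A=H(b)$, then $G_g(n,A,D)$ is $(H,g)$-clustered.
\end{lemma}
\begin{proof}
Reveal the atoms meeting the ball about $v$ one at a time, in breadth-first
order. At each step we take a vertex $u$ already found, and a layer in which
the atom containing $u$ has not yet been revealed. Given the history, the
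other $s-1$ vertices of this atom form a uniformly random subset of the
$n-O(1)$ vertices other than $u$ that lie in no revealed atom of that layer.
The probability that one of them has been found before is $O(1/n)$. The
number of steps is bounded, so $v$ is $g$-bad with probability $O(1/n)$, and
Markov's inequality gives the first statement.

If $v$ is $g$-good, then its ball of radius $g$ in $G_g(n,A,D)$ is contained
in a union of atoms, each attached to the earlier ones at a single vertex.
Every $2$-connected subgraph of such a union lies in one atom, and so does
every edge.
\end{proof}

\section{The independence polynomial}\label{sec_ind}

Throughout this section $H$ is a graph with at least one edge, and
\[
 h=|H|,\qquad k=\Delta(H),\qquad m=m(H),\qquad \theta=h/\alpha(H)>1.
\]
The following bound is the key to all our results. It rests on the fact
that $H(b)$ has only $m$ maximal independent sets, however large $b$ is.

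\begin{lemma}\label{l_Z}
Fix integers $b,D,g\ge1$ and reals $\la,\eps>0$, and let $s=bh$. Then whp
the graph $G=G_g(n,H(b),D)$ satisfies
\[
 \frac{\log Z_G(\la)}{|G|}\le\frac{D\log m}{s}+\la\theta^{-D}+\eps.
\]
\end{lemma}
\begin{proof}
The maximal independent sets of $H(b)$ are the blow-ups of those of $H$.
Hence the disjoint union of $n/s$ copies of $H(b)$ has $m^{n/s}$ maximal
independent sets, each of size at most $n/\theta$.

Fix a set $S\subseteq[n]$ of size $j$. Its preimage under the bijection
defining a layer is a uniformly random set of size $j$, which lies in a
given set of size at most $n/\theta$ with probability at most $\theta^{-j}$.
So $S$ is independent in one layer with probability at most
$m^{n/s}\theta^{-j}$. Since the layers are independent,
\[
 \E Z_{G(n,H(b),D)}(\la)
 \le m^{Dn/s}\sum_{j=0}^n\binom nj\la^j\theta^{-Dj}
 \le\exp\Bigl(\frac{Dn\log m}{s}+n\la\theta^{-D}\Bigr).
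\]
By Markov's inequality, whp the polynomial is at most $n$ times its
expectation. Deleting vertices does not increase it, and whp
$|G|\ge n-\sqrt n$ by Lemma~\ref{l_loc}.
\end{proof}

Given a constant $K\ge1$ and a large integer $d$, we choose
\begin{equation}\label{par}
 D=\Bigl\lceil\frac{K\log d}{\log\theta}\Bigr\rceil,\qquad
 b=\Bigl\lfloor\frac{d}{Dk}\Bigr\rfloor,\qquad s=bh.
\end{equation}
The maximum degree is then at most $Dbk\le d$, and as $d\to\infty$,
\begin{equation}\label{sasy}
 \frac1s\sim\frac{Dk}{dh}\sim\frac{Kk}{h\log\theta}\cdot\frac{\log d}{d}.
\end{equation}

\begin{theorem}\label{th_gen}
Fix $H$, $g\ge1$ and $K\ge1$. For every large $d$ there is an
$(H,g)$-clustered graph $G$ with $\Delta(G)\le d$ and
\begin{equation}\label{Zgen}
 \frac{\log Z_G(d^{K-1})}{|G|}\le\bigl(K^2\sigma(H)+o(1)\bigr)\frac{\log^2d}{d},
\end{equation}
where $o(1)\to0$ as $d\to\infty$. In particular, there are such graphs with
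\begin{equation}\label{agen}
 \frac{\alpha(G)}{|G|}\le\bigl(4\sigma(H)+o(1)\bigr)\frac{\log d}{d}.
\end{equation}
\end{theorem}
\begin{proof}
Apply Lemmas~\ref{l_loc} and~\ref{l_Z} with the parameters \eqref{par},
$\la=d^{K-1}$ and $\eps=1/d$. Since $\theta^D\ge d^K$, whp
$G=G_g(n,H(b),D)$ satisfies
\begin{equation}\label{Zpar}
 \frac{\log Z_G(d^{K-1})}{|G|}\le\frac{D\log m}{s}+\frac2d.
\end{equation}
By \eqref{sigma}, \eqref{par} and \eqref{sasy}, the right-hand side is
asymptotic to $K^2\sigma(H)\log^2d/d$. For \eqref{agen}, take $K=2$ and use
$Z_G(d)\ge d^{\alpha(G)}$.
\end{proof}

\section{Choosing the atoms}\label{sec_atoms}

\subsection{Dense random graphs}

For Theorem~\ref{th1} we need a $K_r$-free graph with very few independent
sets. The complement of a sparse random graph will do.

\begin{lemma}\label{l_ram}
As $r\to\infty$ we have $\sigma_r\le(1+o(1))/(2\log r)$.
\end{lemma}
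\begin{proof}
Let $h=\lceil\exp(\log^2r)\rceil$ and $p=3\log^2r/r$. Let $H$ be the random
graph on $[h]$ in which each pair is a non-edge with probability $p$,
independently. The expected number of copies of $K_r$ is at most
\[
 h^r(1-p)^{\binom r2}\le\bigl(he^{-p(r-1)/2}\bigr)^r=o(1).
\]
Put $u=\log h\sim\log^2r$, $v=\log(1/p)\sim\log r$ and $j_0=u/v+1/2$.
Completing the square,
\[
 \E\, i(H)\le\sum_{j\ge0}h^jp^{\binom j2}
 =e^{vj_0^2/2}\sum_{j\ge0}e^{-v(j-j_0)^2/2}\le2e^{vj_0^2/2}
\]
for large $r$, and $vj_0^2/2\sim\frac12\log^3r$. With probability at least
$1/2$ we have $i(H)\le2\E\, i(H)$. So there is a $K_r$-free graph $H$ on
$[h]$ with
\[
 \log m(H)\le\log i(H)\le\bigl(\tfrac12+o(1)\bigr)\log^3r.
\]
As $2^{\alpha(H)}\le i(H)$, we have $\alpha(H)=O(\log^3r)$, and so
$\log(h/\alpha(H))\sim\log^2r$. Substituting in \eqref{sigma} and using
$\Delta(H)\le h$ gives the result.
\end{proof}

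\begin{proof}[Proof of Theorem~\ref{th1}]
By \eqref{agen} and Lemma~\ref{l_free}, $\gamma(K_r)\le4\sigma(H)$ for every
$K_r$-free graph $H$ with an edge. Thus
\begin{equation}\label{g4s}
 \gamma(K_r)\le4\sigma_r\qquad\text{for all } r\ge3,
\end{equation}
and Lemma~\ref{l_ram} completes the proof.
\end{proof}

\subsection{Complete multipartite graphs}

We next take $H=K_t$. For $t=3$ the bound \eqref{agen} is weaker than
\eqref{old}, so in this case we count the independent sets of a layer more
carefully.

\begin{lemma}\label{l_K3}
For every $g$ and all large $d$ there is a $(K_3,g)$-clustered graph $G$
with $\Delta(G)\le d$ and $\alpha(G)/|G|\le1.91\log d/d$.
\end{lemma}
\begin{proof}
Set
\[
 z=3\log\tfrac32,\qquad x=\tfrac35z=0.72983\ldots,\qquad
 \psi=x\log(ez/x)-\log\tfrac52=0.18636\ldots.
\]
Let $D=\lceil x\log d/\psi\rceil$, $b=\lfloor d/(2D)\rfloor$, $s=3b$ and
$A=K_3(b)$, so that $G(n,A,D)$ has maximum degree at most $d$. We have
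\[
 Z_A(z/s)=3(1+z/s)^b-2\le3e^{z/3}-2=\tfrac52.
\]
Hence a layer has at most $(5/2)^{n/s}(s/z)^j$ independent sets of size $j$.
If $N$ is the number of independent sets of size $j$ in $G(n,A,D)$, it
follows that
\[
 \E N\le\binom nj\left(\frac{(5/2)^{n/s}(s/z)^j}{\binom nj}\right)^{D}.
\]
Take $j=\lceil xn/s\rceil$. As $n\to\infty$, the quantity
$\frac sn\log\binom nj$ tends to a limit of the form $x\log(es/x)+O(1/s)$.
Therefore
\[
 \limsup_{n\to\infty}\frac sn\log\E N
 \le x\log\frac{es}{x}-D\psi+O(D/s)
 \le x\log\frac{es}{xd}+O(D/s).
\]
This is negative for large $d$, since $s=\Theta(d/\log d)$. So whp $N=0$,
and then $\alpha(G(n,A,D))\le xn/s$. Finally,
\[
 \frac xs\sim\frac{2xD}{3d}\sim\frac{2x^2}{3\psi}\cdot\frac{\log d}{d},
 \qquad\text{where}\quad\frac{2x^2}{3\psi}=1.905\ldots.
\]
By Lemma~\ref{l_loc} we may take $G=G_g(n,A,D)$ for a large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
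Let $g=|F|$. By Lemma~\ref{l_free}, all $(K_3,g)$-clustered graphs and all
$(K_t,g)$-clustered graphs are $F$-free. The two bounds follow from
Lemma~\ref{l_K3}, and from \eqref{agen} with $H=K_t$.
\end{proof}

Since Lemma~\ref{l_Z} has no error term depending on $H$, it also applies
when $t$ grows with $d$.

\begin{proof}[Proof of Theorem~\ref{th3}]
We may assume that $d$ exceeds any given absolute constant $d_0$: for
$d\le d_0$ a single vertex will do, provided $C\ge d_0$.

Suppose first that $t\le\sqrt d$. Let
$D=\lceil2\log d/\log t\rceil\le3\log d/\log t$ and
$b=\lfloor d/(Dt)\rfloor$. Then $b\ge1$, so $s=bt\ge d/(2D)$. Apply
Lemmas~\ref{l_loc} and~\ref{l_Z} with $H=K_t$, $\la=d$ and $\eps=1/d$. We
obtain a $(K_t,g)$-clustered graph $G$ with $\Delta(G)\le d$ and
\[
 \frac{\alpha(G)\log d}{|G|}\le\frac{D\log t}{s}+\frac2d
 \le\frac{2D^2\log t+2}{d}\le\frac{20\log^2d}{d\log t}.
\]
Its balls of radius $g$ are $t$-colourable by Lemma~\ref{l_free}. If
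$t>\sqrt d$, use the graph just constructed for $t'=\lfloor\sqrt d\rfloor$,
noting that $\log t'\ge\frac13\log t$.
\end{proof}

\section{Random independent sets}\label{sec_av}

To prove Theorem~\ref{th4} we need to know that our graphs have many
independent sets. We find them by running the random greedy algorithm and
passing to the infinite tree of atoms. This way of analysing the algorithm
on locally tree-like structures is standard; see, for example,~\cite{GG}.

\begin{lemma}\label{l_greedy}
Fix $A$ with $|A|=s\ge2$, an integer $D\ge2$ and $0<\eps<1/2$. Suppose that
$\tau=\eps^{-D}/(s-1)<1$. Then whp
\[
 \log i\bigl(G(n,A,D)\bigr)\ge(1-2\eps)\frac ns\log(1/\tau).
\]
\end{lemma}
\begin{proof}
In a graph of maximum degree at most $Ds$, give the vertices independent
arrival times, uniform on $[0,1]$. Accept a vertex on arrival if none of its
neighbours has been accepted, and let $J$ be the set of vertices accepted by
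time $\tau$. The probability that the times decrease along some path of
length $\ell$ starting at a given vertex $v$ is at most $(Ds)^\ell/\ell!$.
If there is no such path, then the fate of $v$ is decided within the ball of
radius $\ell$ about $v$. In particular, $J$ is also well defined on infinite
graphs.

Let $\cT$ be the infinite tree of cliques in which every vertex lies in $D$
copies of $K_s$. Choose one clique as the root, so that each vertex $u$ has
one parent clique and $D-1$ child cliques. Let $\cT_u$ be the graph spanned
by $u$ and its descendants. Let $f(\xi)$ be the probability that $u$ is
accepted by time $\xi$ when the algorithm runs on $\cT_u$ alone.

Consider a child clique $Q$ of $u$. Until a vertex of $Q$ is accepted, the
graphs $\cT_w$ with $w\in Q\setminus\{u\}$ evolve as they would in
isolation. So, given that $u$ arrives at time $\xi$, the probability that no
vertex of $Q$ has been accepted earlier is $q(\xi)=(1-f(\xi))^{s-1}$. These
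events are independent for different $Q$. As $q$ is decreasing,
\[
 f(\tau)=\int_0^\tau q(\xi)^{D-1}\,d\xi\ge\tau q(\tau)^{D-1}.
\]
If $q(\tau)>\eps$, this gives
$q(\tau)\le\exp(-(s-1)\tau\eps^{D-1})=e^{-1/\eps}<\eps$, a contradiction.
Thus $q(\tau)\le\eps$. By the same reasoning, the root clique misses $J$
with probability $(1-f(\tau))^s\le\eps$. By symmetry, each vertex of $\cT$
therefore lies in $J$ with probability at least $(1-\eps)/s$.

Choose $\ell$ with $(Ds)^\ell/\ell!\le\eps/(2s)$. By Lemma~\ref{l_loc}, whp
at most $\sqrt n$ vertices are $\ell$-bad. Fix such an outcome, and run the
algorithm on $G^+$. The ball of radius $\ell$ about an $\ell$-good vertex is
isomorphic to the corresponding ball in $\cT$, so such a vertex lies in $J$
with probability at least $(1-3\eps/2)/s$. Hence $\E|J|\ge(1-2\eps)n/s$ for
large $n$.

For every set $S$ we have $\Pr(J=S)\le\tau^{|S|}$, since all vertices of $J$
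arrive by time $\tau$. So the entropy of $J$ is at least
$\E|J|\log(1/\tau)$. But $J$ is always independent in $G(n,A,D)$, so its
entropy is at most $\log i(G(n,A,D))$.
\end{proof}

We shall also use the inequality
\begin{equation}\label{ent}
 \log i(G)\le\ba(G)\log\bigl(e|G|/\ba(G)\bigr),
\end{equation}
valid for every graph with at least one vertex. Indeed, the left-hand side
is the entropy of a uniformly random independent set. By subadditivity and
concavity it is at most $|G|$ times the binary entropy of $y=\ba(G)/|G|$,
and the latter is at most $y\log(e/y)$.

The lower bound in Theorem~\ref{th4}(i) is not new. It is the argument of
Shearer~\cite{Sh95} and Alon~\cite{Alon} with attention to the constant; see
also~\cite{DKPS}. We include it for completeness.

\begin{lemma}\label{l_alon}
Let $R_t\sim\log t$ be the largest solution of $R=\log(etR/\log2)$. If
$\Delta(G)\le d$ and all neighbourhoods in $G$ are $t$-colourable, then
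$\ba(G)/|G|\ge(1-o(1))\log d/(dR_t)$ as $d\to\infty$.
\end{lemma}
\begin{proof}
A $t$-colourable graph $X$ with at least one vertex has
$\log i(X)\ge|X|\log2/t$. By \eqref{ent}, the ratio $R=\log i(X)/\ba(X)$
then satisfies $R\le\log(etR/\log2)$. Thus $\ba(X)\ge\log i(X)/R_t$.

Choose an independent set $I$ and a vertex $v$ of $G$ uniformly and
independently, and put $\rho=\ba(G)/|G|$. Then $\Pr(v\in I)=\rho$ and
$\E|I\cap N(v)|\le d\rho$. Condition on $v$ and on
$I'=I\setminus(N(v)\cup\{v\})$, and let $X$ be the graph induced by the
neighbours of $v$ that have no neighbour in $I'$. Then $I\setminus I'$ is
uniformly distributed over $\{v\}$ and the $i(X)$ independent sets of $X$.
With $M=d/\log^2d$ and $\pi=\Pr(i(X)\le M)$, we get
\[
 \rho\ge\frac{\pi}{M+1}\qquad\text{and}\qquad
 d\rho\ge(1-\pi)\frac{M}{M+1}\cdot\frac{\log M}{R_t}.
\]
Since $R_t\ge1$, we may assume that $\rho\le\log d/d$. The first inequality
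then gives $\pi=o(1)$, and the second gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4}]
Fix $K>1$, and put
\[
 \eta=\frac{2+K\log\log t}{\log t},
\]
which tends to $0$ as $t\to\infty$. Fix $t\ge8$ with $\eta<1$. Let $H=K_t$,
define $D$, $b$ and $s$ by \eqref{par}, and let $G=G_1(n,K_t(b),D)$. Below,
$o(1)$ refers to $d\to\infty$, with $n$ large in terms of $d$. Note that
$\log s\sim\log d$.

Apply Lemma~\ref{l_greedy} with $\eps=1/\log t$, so that
\[
 \log(1/\tau)=\Bigl(1-\frac{K\log\log t}{\log t}+o(1)\Bigr)\log d.
\]
Deleting a vertex at most halves the number of independent sets. So, using
Lemma~\ref{l_loc} and \eqref{Zpar}, there is an outcome with at most
$\sqrt n$ deleted vertices for which
\begin{equation}\label{two}
 \frac{\log i(G)}{|G|}\ge(1-\eta-o(1))\frac{\log d}{s},\qquad
 \frac{\log Z_G(d^{K-1})}{|G|}\le(K+o(1))\frac{\log d}{s}.
\end{equation}
By Lemma~\ref{l_free}, $G$ is $K_{t+1}$-free and its neighbourhoods are
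$t$-colourable.

For (i), Jensen's inequality gives $Z_G(\la)/i(G)\ge\la^{\ba(G)}$. Taking
$\la=d^{K-1}$ and using \eqref{two} and \eqref{sasy},
\[
 \frac{\ba(G)}{|G|}\le\Bigl(1+\frac{\eta}{K-1}+o(1)\Bigr)\frac1s
 \le\Bigl(1+\frac{\eta}{K-1}+o(1)\Bigr)\frac{K\log d}{d\log t}.
\]
With $K=1+\delta/2$ and $t$ large, this is the required upper bound. The
lower bound is Lemma~\ref{l_alon}.

For (ii) we first make $G$ regular. All but $O(\sqrt n)$ of its vertices
have degree $d'=Db(t-1)\sim d$, and the rest have smaller degree. Take two
copies of the graph and join each vertex of degree less than $d'$ to its
copy. The new edges lie in no triangles. After at most $d'$ repetitions we
have a $d'$-regular $K_{t+1}$-free graph $G^*$. It consists of disjoint
copies of $G$, with extra edges meeting a proportion $O(n^{-1/2})$ of the
vertices. So the first bound in \eqref{two} holds for $G^*$ too. Since
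$y\log(e/y)$ is increasing on $(0,1]$ and $\log s\sim\log d$, \eqref{ent}
now gives
\[
 \frac{\ba(G^*)}{|G^*|}\ge\frac{1-\eta-o(1)}{s}.
\]
On the other hand, the second bound in \eqref{two} gives
\[
 \frac{\alpha(G^*)}{|G^*|}\le\frac{\alpha(G)}{|G|}
 \le\Bigl(\frac{K}{K-1}+o(1)\Bigr)\frac1s.
\]
Choosing first $K$, then $t$, and then $d$ large proves (ii).
\end{proof}

\section{Limits of the extremal constants}\label{sec_lim}

So far $H$ has been a convenient explicit or random graph. But any
$K_r$-free graph is allowed, including a nearly extremal one for some large
degree. In this way a bound for one degree passes to all much larger
degrees, which forces convergence.

\begin{proof}[Proof of Theorem~\ref{th5}]
Lemma~\ref{l_free} and \eqref{Zgen} with $K=1$ give
\[
 \limsup_{d\to\infty}\frac{d}{\log^2d}\,\iota_r(d)\le\sigma_r<\infty.
\]
For the reverse inequality, choose for each $d$ a $K_r$-free graph $G_d$
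with $\Delta(G_d)\le d$ and $\log i(G_d)/|G_d|\le\iota_r(d)+1/d$. Since
$2^{\alpha(G_d)}\le i(G_d)$, the bound just proved shows that
$\alpha(G_d)/|G_d|=O(\log^2d/d)$. So for large $d$ the graph $G_d$ has an
edge, and $\log(|G_d|/\alpha(G_d))\ge(1-o(1))\log d$. As
$m(G_d)\le i(G_d)$, it follows that
\[
 \sigma_r\le\sigma(G_d)\le(1+o(1))\frac{d}{\log^2d}\bigl(\iota_r(d)+1/d\bigr).
\]
This proves the first statement.

If $\Delta(G)\le d$, then $\alpha(G)\ge|G|/(d+1)$, and so
\[
 i(G)\le\sum_{j\le\alpha(G)}\binom{|G|}{j}
 \le\Bigl(\frac{e|G|}{\alpha(G)}\Bigr)^{\alpha(G)}
 \le\bigl(e(d+1)\bigr)^{\alpha(G)}.
\]
Hence $\iota_r(d)\le a_{K_r}(d)\log(e(d+1))$, which gives the lower bound in
the second statement. The upper bound is \eqref{g4s}.
\end{proof}

Theorem~\ref{th5} reduces the dependence on $r$ in the problem of Ajtai,
Erd\H os, Koml\'os and Szemer\'edi, up to a factor $4$, to the behaviour of
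$\sigma_r$. We know of no graphs that improve on Lemma~\ref{l_ram}.

\begin{question}
Is it true that $\sigma_r\sim1/(2\log r)$ as $r\to\infty$?
\end{question}

Since $\sigma_3=1/2$, for triangle-free graphs \eqref{g4s} only recovers
\eqref{old}. Together with Theorem~\ref{th2}, this raises the possibility
that the chromatic number of $F$ decides exactly when clustering helps.

\begin{question}
Is $\gamma(F)=2$ for every $3$-colourable graph $F$ that contains a cycle?
\end{question}

\end{document}
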